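\documentclass[10pt]{amsart}
\usepackage{amssymb, mathrsfs}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\vv}{\mathbf v}
\newcommand{\kk}{\mathbf k}
\newcommand{\nn}{\mathbf n}
\newcommand{\cE}{\mathcal E}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Steep jets and singularities of water waves in 2D]{Steep jets and the formation of genuine singularities for deep water waves in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

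\begin{abstract}
The 2d gravity water wave equation in infinite depth can be solved through overturning, so a wave that ceases to be a graph need not be singular. We give conditions on the initial data that force a genuine singularity: beyond an explicit time there is no $C^2$ solution with a non-self-intersecting interface, whether a graph or not. The main condition is scaling invariant, needs no symmetry, and holds on open sets of smooth graphs of arbitrarily small slope. We also prove that water with a flat surface becomes singular after a strong symmetric impulse. On the line this happens whenever the center is set in upward motion. In the periodic case it happens for every non-constant profile. The proofs rest on two a priori estimates for finite energy solutions of any size and shape: the depth reached by the air grows at most linearly in time, and a solution that lives until time $4t$ has velocity potential at least $-t^3/24$ at time $t$, up to lower order terms.
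\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We study a two dimensional body of water of infinite depth, modeled as an incompressible, irrotational perfect fluid of unit density. At time $t$ it fills a region $\Omega(t)$, bounded above by the interface $\Gamma(t)$. The air exerts no pressure, there is no surface tension, and gravity is $-\kk$ with $\kk=(0,1)$. In terms of the velocity $\vv=(u,v)=\nabla\phi$ and the pressure $P$, the equations are
\begin{equation}\label{euler}
\begin{cases}
\ \Delta\phi=0,\qquad \phi_t+\frac12|\nabla\phi|^2+y+P=0&\text{in }\Omega(t),\\
\ P=0&\text{on }\Gamma(t),\\
\ \Gamma(t)\text{ is transported by }\vv .
\end{cases}
\end{equation}

Nalimov \cite{na}, Yosihara \cite{yo} and Craig \cite{cr} solved the Cauchy problem locally for small data. Wu \cite{wu1} proved that the Taylor sign condition $-\partial P/\partial\nn>0$ is automatic, and obtained local solutions for arbitrary Sobolev data with a non-self-intersecting interface. Her theory does not distinguish between graphs and overhanging curves. Small localized data give almost global \cite{wu3} and in fact global solutions \cite{ip, ad, hit, it}. Without localization, extended lifespans are known \cite{bfp, wuq, dip, zh}; see \cite{ipt} for the present state of that theory and for global results in higher dimensions. The theorem of Wu in \cite{wuq} is distinguished by allowing steep interfaces and large velocities, with smallness measured in a scaling invariant norm. It raises the complementary question of which scaling invariant conditions prevent a solution from living long.

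Much less is known about this. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{turn} showed that a graph can overturn, but the solution stays smooth when it does. Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{splash0, splash}, and Coutand and Shkoller \cite{cs}, constructed splash singularities, at which the interface touches itself. They solve backward for a short time from the splash, so their data are already close to self-intersection. To reach a splash from a graph was posed as a problem in \cite{splash0}, and a computer-assisted strategy is developed in \cite{stab}. Interfaces that have angled crests from the start are treated in \cite{kw, wu8, agr, ceg}. Breakdown in other configurations, involving rigid walls, a second phase or a cavity, is studied in \cite{zhou, co, ly}. We know of no published condition on smooth data for \eqref{euler} that forces a singularity, other than closeness to a solution already known to splash.

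In this paper we give such conditions. By a singularity we mean that there is no classical solution in the sense of Definition~\ref{def} below, where the interface is any embedded $C^2$ curve. Overturning does not count, and no change of parametrization removes the singularity. Let $\psi$ be the trace of $\phi$ on the interface. We prove the following.
\begin{enumerate}
\item Suppose that, initially, $\psi-Wy$ attains its minimum at a point where the velocity is within $\theta W$ of $W\kk$, for some $\theta<\frac12$. If $W$ is large compared with the velocity scale defined by the energy and the sizes of $\psi$ and $y$, a singularity forms by time $4W$. This covers open sets of graphs of arbitrarily small slope.
\item Suppose that still water with a flat surface receives an impulse $\psi=\kappa f$ with $f$ even. This is the impulsive Cauchy--Poisson problem, cf.\ \cite{tmb}. For large $\kappa$ a singularity forms, on the line if the center moves upward, and in the periodic case for \emph{every} non-constant $f$.
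\end{enumerate}
Precise statements are in \S\ref{main1} and \S\ref{main2}. These are large data results, and they leave open whether all small nonlocalized data are global. We also do not decide whether the singularity is a splash or a loss of smoothness.

\subsection{The ideas behind the results, and their sources}
Along a particle of the interface, Bernoulli's law reads $\psi_t=\frac12|\vv|^2-y$, so the potential is the action. A projectile thrown from $y=0$ with velocity $(u,v)$ lands after time $2v$ with action
\begin{equation}\label{projectile}
u^2v-\tfrac13v^3 .
\end{equation}
This is negative when the launch is within $30^\circ$ of the vertical. If the energy is small on the scale of the flight, the bulk of the water stays at a potential close to zero. A steep jet then comes back with the wrong potential and cannot be absorbed.

Two difficulties stand between this picture and a proof, and both must be met with no control on the geometry. First, particles are not projectiles: they can be pushed by other jets, and the interface can fold in any way. We therefore follow the minimum of
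\begin{equation}\label{GW}
G_W=\phi+(t-W)y+\tfrac16(t-W)^3,
\end{equation}
which is the potential relative to a uniform flow in free fall. The Taylor sign condition makes this minimum a \emph{concave} function of time (Lemma~\ref{concave}).

Second, the returning jet could drill a thin air channel and never meet the bulk. One expects hydrostatic pressure to close such a channel. But thin channels cost almost no energy, and they could open and close arbitrarily fast. We find a particle near the bottom of the channel whose potential, and hence whose past action, is bounded. It must have stayed there for a definite time. The angle around this particle is single valued in the water, so it can be used as a test function in the momentum equation. This shows that the pressure near the channel is far below hydrostatic, which is impossible (Theorem~\ref{depth}).

Several ingredients are classical. Positivity of the pressure is the argument of \cite{wu1}. Testing the momentum equation to obtain inequalities with a sign goes back, in this subject, to the virial identities of Benjamin and Olver \cite{bo}; see also Sideris \cite{si}, Alazard, Ifrim and Tataru \cite{ait}, and Alazard and Zuily \cite{az}. For the least action viewpoint see \cite{br, lp}. That thin jets are nearly ballistic is familiar from the work of Longuet-Higgins \cite{lh}, and that sharp crests fall freely is known from \cite{kw, wu8, agr}. The choice of a good circle in Theorem~\ref{depth} is the Courant--Lebesgue argument.

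\subsection{Plan of the paper}
The a priori estimates are stated and proved in \S\ref{main1}. The theorems on singularities are stated in \S\ref{main2} and proved in \S\ref{proof}. Appendix~\ref{notations} lists the notation. Appendix~\ref{iden} contains the integral identities and two elementary lemmas.

\subsection{Conventions}
We identify $(x,y)$ with $z=x+iy$, and $\mathscr P_-$ is the lower half plane. We treat two settings together: the whole line, and waves of period $\lambda$ in $x$.

\begin{definition}\label{def}
A \emph{classical solution} on $[0,T]$ is a pair $(z,\phi)$ with the following properties.
\begin{enumerate}
\item $z=x+iy\in C^2(\R\times[0,T])$. Each $z(\cdot,t)$ is injective, with $z_\alpha\ne0$. Its image is $\Gamma(t)$, and $\Omega(t)$ is the region below it.
\item $\phi$ is $C^2$ on $\{(z,t):z\in\overline{\Omega(t)}\}$ and harmonic in $z$. The functions $\phi$, $\nabla\phi$, $\phi_t$ are bounded.
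\item On $\Gamma(t)$ we have $z_t=\nabla\phi$, and $P:=-\phi_t-\frac12|\nabla\phi|^2-y$ vanishes.
\item On the line, $z_\alpha\to1$, $y\to0$ and $\psi:=\phi(z(\alpha,t),t)\to0$ as $|\alpha|\to\infty$. In the periodic case, $z-\alpha$ and $\phi$ have period $\lambda$.
\item The energy
\[
E=\frac12\iint_{\Omega(t)}|\vv|^2+\iint_{\Omega(t)\triangle\mathscr P_-}|y|,
\]
taken over one period in the periodic case, is finite and constant.
\end{enumerate}
The solution is \emph{symmetric} if $z(-\alpha,t)=-\overline{z(\alpha,t)}$ and $\phi$ is even in $x$.
\end{definition}

Smooth data of finite energy, with decaying or periodic potential, generate such a solution by the local theory \cite{wu1}. It persists while its Sobolev norms and chord-arc constant stay bounded, and by uniqueness it is symmetric if the data are. No estimate below depends on these norms, or on the bounds in item 2. The flow of $\vv$ is an area preserving homeomorphism from $\overline{\Omega(0)}$ to $\overline{\Omega(t)}$, and $D_t=\partial_t+\vv\cdot\nabla$. We always exclude the state of rest.

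\section{A priori results on the structure of large solutions}\label{main1}

For $T>0$ put $\cE_T=E$ on the line, and $\cE_T=E\lceil T^2/\lambda\rceil$ in the periodic case. A vertical strip of width at most $T^2$ contains at most the energy $\cE_T$. The particles that lie in such a strip at one time also have kinetic energy at most $\cE_T$ at every other time. The data enter our estimates only through
\begin{equation}\label{ell}
\ell_T=\cE_T^{1/6}+\|\psi(\cdot,0)\|_{L^\infty}^{1/3}+\|y(\cdot,0)\|_{L^\infty}^{1/2}.
\end{equation}
When $T$ is fixed we write $\cE$ and $\ell$. By Lemma~\ref{minp}, $|\phi|\le\ell^3$ in $\Omega(0)$. In this section $C$ denotes universal constants.

\begin{lemma}\label{basic}
For a classical solution, $P\ge0$. On the interface,
\begin{equation}\label{taylor}
z_{tt}+\kk=a\,\nn,\qquad a\ge0,
\end{equation}
where $\nn$ is the outward unit normal. For every $W\in\R$, the harmonic function $G_W$ of \eqref{GW} satisfies
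\begin{equation}\label{dG}
\nabla G_W=\vv+(t-W)\kk,\qquad D_tG_W=\tfrac12|\nabla G_W|^2-P .
\end{equation}
Along any $C^1$ path $\gamma(t)\in\overline{\Omega(t)}$,
\begin{equation}\label{path}
\frac d{dt}\phi(\gamma(t),t)\le\tfrac12|\dot\gamma|^2-\Im\gamma .
\end{equation}
\end{lemma}

\begin{proof}
The function $P$ is superharmonic, bounded below, and zero on $\Gamma(t)$. So $P\ge0$ by Lemma~\ref{minp}, and $-\nabla P=a\nn$ on $\Gamma(t)$ with $a\ge0$. Since $D_t\vv+\kk=-\nabla P$, we get \eqref{taylor}. For any path,
\[
\frac d{dt}\phi(\gamma,t)=\tfrac12|\dot\gamma|^2-\Im\gamma-\tfrac12|\vv-\dot\gamma|^2-P .
\]
This gives \eqref{path}. Taking $\dot\gamma=\vv$ gives \eqref{dG}.
\end{proof}

Define
\begin{equation}\label{gW}
g_W(t)=\inf_{\Gamma(t)}G_W(\cdot,t).
\end{equation}
By \eqref{dG} and the boundedness of $\vv$, this is a Lipschitz function of $t$. For $t\le W$ the function $G_W$ is bounded below in $\Omega(t)$, so Lemma~\ref{minp} gives
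\begin{equation}\label{inside}
g_W(t)=\inf_{\Omega(t)}G_W(\cdot,t),\qquad t\le W .
\end{equation}

\begin{lemma}\label{concave}
Let $0<W\le t_2\le T$. Assume that for each $t\in(W,t_2)$ there is $h>0$ such that $\Gamma(t)\subset\{y>-h\}$ and
\begin{equation}\label{barrier}
g_W(t)<\tfrac16(t-W)^3,\qquad g_W(t)<\inf_{\{y=-h\}}G_W(\cdot,t).
\end{equation}
Then $g_W$ is concave on $[0,t_2]$. In particular, it is always concave on $[0,W]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{touch}, it suffices to touch $g_W$ from above, at each $t_0\in(0,t_2)$, by a $C^2$ function whose second derivative at $t_0$ is nonpositive.

Suppose first that the infimum in \eqref{gW} is not attained at $t_0$. Then we are on the line. There $G_W\to\frac16(t-W)^3$ at the two ends of $\Gamma(t)$, so $g_W\le\frac16(t-W)^3$, with equality at $t_0$. By \eqref{barrier}, $t_0\le W$. Hence $\frac16(t-W)^3$ is the required function.

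Now suppose that the infimum is attained at $z(\alpha,t_0)$. This point minimizes $G_W$ over the nearby water. For $t_0\le W$ this is \eqref{inside}. For $t_0>W$ it follows from \eqref{barrier} and Lemma~\ref{minp}, applied in $\Omega(t_0)\cap\{y>-h\}$. Hence $\nn\cdot\nabla G_W\le0$ there. The function $q(t)=G_W(z(\alpha,t),t)$ touches $g_W$ from above, and $q'=\frac12|z_t+(t-W)\kk|^2$. By \eqref{taylor},
\[
q''(t_0)=(z_{tt}+\kk)\cdot\nabla G_W=a\,\nn\cdot\nabla G_W\le0.\qedhere
\]
\end{proof}

The next lemma says that the pressure is hydrostatic on average. Fix an even function $\beta\in C_c^\infty(-1,1)$ with $\beta\ge0$ and $\int\beta=1$. For the square $Q$ with center $x_Q-id$ and half side $R$, write
\[
\langle F\rangle=\frac1{R^2}\iint\beta\Big(\frac{x-x_Q}R\Big)\beta\Big(\frac{y+d}R\Big)F\,dx\,dy .
\]

\begin{lemma}\label{hydro}
Let $\cE^{1/3}\le R\le\min\{d,T^2/2\}$. Assume that $Q\subset\Omega(t)$ for all $t$ in an interval $J\subset[0,T]$. Then
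\begin{equation}\label{eq:hydro}
\Big|\int_J\langle P\rangle\,dt-|J|\,d\,\Big|\le C\Big(\frac{\cE}R\Big)^{1/2}\big(\sqrt d+|J|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $b_1(x)=\beta((x-x_Q)/R)$ and $b_2(y)=\int_{-\infty}^{(y+d)/R}\beta$. Identity \eqref{mom} with $m=b_1b_2\kk$ reads
\[
\frac d{dt}\iint_{\Omega}b_1b_2v=R\langle P\rangle+\iint_\Omega\big(b_1b_2'v^2+b_1'b_2uv\big)-\iint_\Omega b_1b_2 .
\]
We have $\iint_{\mathscr P_-}b_1b_2=Rd$. For every $h>0$, the part of $\Omega\triangle\mathscr P_-$ in the strip $|x-x_Q|\le R$ has area at most $4Rh+\cE/h$. So this area is at most $C\sqrt{R\cE}$, and
\[
\Big|\iint_\Omega b_1b_2-Rd\Big|\le C\sqrt{R\cE},\qquad\Big|\iint_\Omega b_1b_2v\Big|\le C\sqrt{Rd\,\cE}.
\]
The quadratic terms are bounded by $C\cE/R\le C\sqrt{R\cE}$. Integrate over $J$ and divide by $R$.
\end{proof}

We can now prove the first main estimate.

\begin{theorem}\label{depth}
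There is a universal constant $M\ge1$ with the following property. Consider a classical solution on $[0,T]$ with $T\ge M\ell_T$, and put $D=M\ell_TT$. Then for all $t\in[0,T]$,
\begin{equation}\label{eq:depth}
\Gamma(t)\subset\{y>-D\},\qquad\text{and}\qquad|\phi(\cdot,t)|\le TD\ \text{ on }\{y=-2D\}.
\end{equation}
\end{theorem}

\begin{proof}
We use a small constant $\epsilon\le\frac1{10}$, and then take $M\ge1/\epsilon$ large. The constants $C$, $C_1$, $C_2$ depend on neither. With $R=\epsilon D$ we have
\[
M^2\ell^2\le D\le T^2,\qquad \cE\le R^3 .
\]
Suppose that the first assertion fails. The function $\inf_\alpha y(\alpha,t)$ is continuous and is at least $-\ell^2$ at $t=0$. Let $t_1$ be the first time at which it equals $-D$. The infimum is then attained, at a point $z_*\in\Gamma(t_1)$, and
\begin{equation}\label{halfplane}
\{y<-D\}\subset\Omega(t),\qquad 0\le t\le t_1 .
\end{equation}

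{\sf Step 1. A particle of bounded potential near $z_*$.} For $z\in\Omega(t_1)$, let $A(z)=\int_0^{t_1}|\vv|^2dt$, computed along the particle that is at $z$ at time $t_1$. Let $S_r$ be the circle $|z-z_*|=r$, and let $S_r^-$ be its open lower half, which lies in $\Omega(t_1)$. Since the flow preserves area,
\[
\int_{R/8}^{R/4}\Big(\frac1T\int_{S_r^-}A\,ds+\int_{S_r\cap\Omega(t_1)}|\vv|^2\,ds\Big)dr\le4\cE .
\]
Choose $r$ for which the integrand is at most $32\cE/R$. There is then a point $z_1\in S_r^-$ with $A(z_1)\le C\cE T/R^2\le CT^3$. By \eqref{dG} with $W=0$, and $P\ge0$,
\[
\phi(z_1,t_1)+t_1\Im z_1+\tfrac16t_1^3\le\ell^3+A(z_1)+\tfrac13t_1^3 .
\]
As $|\Im z_1|\le2T^2$, this gives $\phi(z_1,t_1)\le CT^3$.

The curve $\Gamma(t_1)$ is connected and unbounded, and it contains $z_*$. So it meets $S_r$. Follow $S_r$ from $z_1$ to the first point of the interface, say $z(\alpha_0,t_1)$. By the Cauchy--Schwarz inequality, $\phi$ changes by at most $C\sqrt\cE$ along this arc. Hence $\psi(\alpha_0,t_1)\le CT^3$.

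{\sf Step 2. This particle has been near $z_*$ for some time.} Write $z_0(t)=z(\alpha_0,t)$. The pressure vanishes along it, and $\Im z_0(t_1)<0$. So \eqref{dG} gives
\[
\frac12\int_0^{t_1}|\dot z_0+t\kk|^2dt=\psi(\alpha_0,t_1)+t_1\Im z_0(t_1)+\tfrac16t_1^3-\psi(\alpha_0,0)\le CT^3 .
\]
Thus $\int_0^{t_1}|\dot z_0|^2dt\le C_1T^3$. Put $\tau=R^2/(16C_1T^3)$. Then
\begin{equation}\label{marker}
|z_0(t)-z_*|\le R/2\qquad\text{for }\max\{0,t_1-\tau\}\le t\le t_1 .
\end{equation}
At $t=0$ the whole interface lies above $-\ell^2>-D/2$, so \eqref{marker} fails there. Hence $\tau<t_1$. Let $J=[t_1-\tau,t_1]$.

{\sf Step 3. The pressure near $z_*$ is small.} The flow identifies
\[
\{(z,t):\ t\in J,\ z\in\overline{\Omega(t)},\ z\ne z_0(t)\}
\]
with the product of $J$ and a closed half plane minus one boundary point. This set is simply connected, so $\arg(z-z_0(t))$ has a continuous determination on it. For $|z-z_*|>R/2$, the quotient $(z-z_0(t))/(z-z_*)$ has positive real part, by \eqref{marker}. Subtracting its principal argument, we obtain a continuous determination $\vartheta(z,t)$ of $\arg(z-z_*)$ on
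\[
\{(z,t):\ t\in J,\ z\in\overline{\Omega(t)},\ |z-z_*|>R/2\}.
\]
Locally, $\vartheta$ is a smooth branch of $\arg(z-z_*)$ that does not depend on $t$. The part of this set where $y<-D$ is connected, by \eqref{halfplane}. We may therefore assume that $-\pi<\vartheta<0$ on that part.

Fix a smooth $\rho\ge0$ that is supported in $[\frac34,5]$ and equals $1$ on $[1,4]$. Fix a smooth nondecreasing $\chi$ such that $\chi'$ has compact support and equals $1$ on $[-\pi,0]$. The vector field
\[
m=\rho(|z-z_*|/R)\,\chi(\vartheta)\,i(z-z_*)
\]
is $C^1$ on the closed fluid region, although its values on opposite banks of the air need not match. It satisfies
\[
m_t=0,\qquad|m|\le CR,\qquad|\nabla m|\le C,\qquad\dv m=\rho\,\chi'(\vartheta)\ge0 .
\]
Moreover $\dv m=1$ on the square $Q$ with center $z_*-2iR$ and half side $R$. Integrating \eqref{mom} over $J$, and using $P\ge0$, we get
\[
\int_J\iint_QP\le C\big(R^2\sqrt\cE+\tau\cE+\tau R^3\big).
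\]
Hence $\int_J\langle P\rangle\,dt\le C(\sqrt\cE+\tau R)$.

{\sf Step 4. The contradiction.} Apply Lemma~\ref{hydro} to $Q$, with $d=D+2R$. Since $\sqrt{\cE/R}\le R$, we obtain
\[
\tau D\le C_2\big(\epsilon^{-1/2}\sqrt\cE+\epsilon\,\tau D\big).
\]
Fix $\epsilon$ so that $C_2\epsilon\le\frac12$. Then $\tau D\le2C_2\epsilon^{-1/2}\ell^3$. On the other hand, $\tau D=\epsilon^2M^3\ell^3/(16C_1)$ by definition. These are incompatible for large $M$. This proves the first assertion.

{\sf Step 5. The potential at depth.} Now let $Q$ have its center on $\{y=-2D\}$ and half side $D/2$. By Bernoulli's law,
\[
\frac d{dt}\langle\phi\rangle=-\big(\langle P\rangle-2D\big)-\tfrac12\langle|\vv|^2\rangle .
\]
The last term is at most $C\cE/D^2\le C\ell^2$. Also $\sqrt{\cE/D}\le\ell^2$. So Lemma~\ref{hydro} gives $|\langle\phi\rangle|\le C\ell^2T$ on $[0,T]$. The mean value property gives $|\nabla\phi|\le C\sqrt\cE/D$ on $Q$, so $\phi$ oscillates by at most $C\ell^3$ there. Hence $|\phi|\le C\ell^2T$ on $\{y=-2D\}$. This is at most $TD$ for large $M$, because $TD\ge M^2\ell^2T$.
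\end{proof}

The second main estimate restricts the solution at time $W$, provided that it survives until time $4W$.

\begin{theorem}\label{potential}
Let $C_0=64M$. Consider a classical solution on $[0,4W]$ with $W\ge C_0\ell$, where $\ell=\ell_{4W}$. Then
\begin{equation}\label{eq:potential}
\phi(\cdot,W)\ge-\tfrac1{24}W^3-C_0\,\ell\,W^2\qquad\text{in }\Omega(W).
\end{equation}
\end{theorem}

\begin{proof}
Let $T=4W$, $D=M\ell T$ and $\mu=4TD=C_0\ell W^2$. Write $g=g_W$. From \eqref{ell},
\begin{equation}\label{g0}
|g(0)+\tfrac16W^3|\le2W\ell^2 .
\end{equation}
Since $G_W=\phi$ at $t=W$, the failure of \eqref{eq:potential} implies $g(W)\le-\frac1{24}W^3-\mu$. Assume this. Then $(g(W)-g(0))/W\le\frac18W^2$. Consequently, if $g$ is concave on $[0,t_2]$ with $t_2\ge W$, then
\begin{equation}\label{line}
g(t)\le L(t):=-\tfrac1{24}W^3-\mu+\tfrac18W^2(t-W),\qquad W\le t\le t_2 .
\end{equation}
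For $s=t-W\ge0$ we have
\begin{equation}\label{cubic}
\tfrac16s^3-L(t)=\mu+\tfrac1{24}(2s-W)^2(s+W)\ge4TD .
\end{equation}
By Theorem~\ref{depth}, $G_W\ge\frac16s^3-3TD$ on $\{y=-2D\}$. So \eqref{barrier} holds with $h=2D$ whenever
\begin{equation}\label{boot}
g(t)<\tfrac16(t-W)^3-3TD .
\end{equation}
This inequality is true at $t=W$. If it is true on $[W,t_2)$, then $g$ is concave on $[0,t_2]$ by Lemma~\ref{concave}. In that case \eqref{line} and \eqref{cubic} show that it is true at $t_2$ as well. By continuity it holds on $[W,T]$, and therefore
\[
g(T)\le L(T)\le\tfrac13W^3 .
\]

On the other hand, along any particle of the interface, \eqref{dG} and the Cauchy--Schwarz inequality give
\[
G_W(T)-G_W(0)\ge\frac12\int_0^T(y_t+t-W)^2dt\ge\frac{\big(y(T)-y(0)+4W^2\big)^2}{8W}.
\]
By Theorem~\ref{depth}, $y(T)-y(0)\ge-D-\ell^2\ge-\frac12W^2$. With \eqref{g0} this gives
\[
g(T)\ge\tfrac{49}{32}W^3-\tfrac16W^3-2W\ell^2>W^3,
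\]
a contradiction.
\end{proof}

For symmetric solutions we also obtain a bound at a single point. If $x(\alpha,t)=0$, then $z(-\alpha,t)=z(\alpha,t)$, so $\alpha=0$. Thus the interface meets the axis $x=0$ only once, at the height $Y(t)=y(0,t)$. The axis is in the water below this point and in the air above it. The normal there is $\kk$, so $Y''\ge-1$ by \eqref{taylor}. In the periodic case the same statements hold on the line $x=\lambda/2$, with $Y(t)=y(\lambda/2,t)$.

\begin{proposition}\label{wall}
Consider a symmetric classical solution on $[0,T]$ with $T\ge M\ell_T$. On each axis of symmetry described above,
\begin{equation}\label{eq:wall}
\min\{Y'(s),\,T/4\}^3\le9M\ell_TT^2,\qquad0\le s\le T/2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $V=\min\{Y'(s),T/4\}$, which we may assume positive. For $s\le t\le s+2V$, consider the point of the axis at height
\[
\eta(t)=-2D+V(t-s)-\tfrac12(t-s)^2 .
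\]
Since $Y(s)>-D$ and $Y''\ge-1$, we have $\eta<Y$, so this path stays in the water. It begins and ends on $\{y=-2D\}$. By \eqref{eq:depth} and \eqref{path},
\[
-2TD\le\int_s^{s+2V}\big(\tfrac12\dot\eta^2-\eta\big)dt=-\tfrac13V^3+4DV\le-\tfrac13V^3+TD.\qedhere
\]
\end{proof}

\subsection{Scaling}\label{scaling}
If $(z,\phi)$ is a solution and $\sigma>0$, then so is
\[
\big(\sigma^2z(\alpha/\sigma^2,t/\sigma),\ \sigma^3\phi(z/\sigma^2,t/\sigma)\big).
\]
Times and velocities are multiplied by $\sigma$, lengths by $\sigma^2$, and the energy by $\sigma^6$. Hence $\ell_T$ scales like a velocity. The ratio $W/\ell_{4W}$ is invariant, and it plays the role of a Froude number.

\section{The formation of singularities}\label{main2}

Let $C_*=8(C_0+1)$. Our first theorem holds in both settings and assumes no symmetry.

\begin{theorem}\label{thm1}
Let $W>0$ and $0\le\theta<\frac12$. Assume that $\psi(\cdot,0)-Wy(\cdot,0)$ attains its minimum at a point $\alpha_0$, and that
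\begin{equation}\label{criterion}
|z_t(\alpha_0,0)-W\kk|\le\theta W,\qquad(1-4\theta^2)\,W>C_*\,\ell_{4W}.
\end{equation}
Then there is no classical solution on $[0,4W]$ with these data.
\end{theorem}

\begin{corollary}\label{cor}
For every $\delta>0$ there is a non-empty open set of smooth data of finite energy on the line with the following properties. The interface is a graph. Its slope, its height and the fluid velocity are all smaller than $\delta$. No classical solution exists on $[0,\delta]$.
\end{corollary}

Here it is enough to perturb the data slightly in the energy and in the supremum norms of $y$, $\psi$, $z_t$ and the slope.

In the second theorem the initial surface may be exactly flat. We write $f^{\mathcal H}$ for the bounded harmonic extension to $\Omega(0)$ of a function $f$ on $\Gamma(0)$.

\begin{theorem}\label{thm2}
1. In either setting, let the data be symmetric, and let $V=y_t(0,0)$. If $V>C_*\ell_{4V}$, there is no symmetric classical solution on $[0,4V]$. On the line, this applies to a flat surface with $\psi(\cdot,0)=\kappa f$, for all large $\kappa$, whenever $f$ is an even Schwartz function with $|\partial_x|f(0)>0$.

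2. In the periodic setting, fix a smooth symmetric interface $\Gamma(0)$ and a smooth even function $f$ on it. Assume one of the following:
\begin{itemize}
\item[(a)] $\Gamma(0)$ is flat and $f$ is not constant;
\item[(b)] for some $h$, the integral of $\partial_yf^{\mathcal H}$ over one period of $\Omega(0)\cap\{y>h\}$ is positive.
\end{itemize}
Then there are $\kappa_0$ and $K$ such that, for $\kappa\ge\kappa_0$, there is no symmetric classical solution on $[0,K\kappa]$ with $\psi(\cdot,0)=\kappa f$.
\end{theorem}

\begin{remark}
In each case the Sobolev solution of \cite{wu1} has a finite maximal time of existence, bounded as stated. As this time is approached, either its chord-arc constant or its Sobolev norm is unbounded. In particular, smooth graphs, and even flat surfaces, develop genuine singularities.
\end{remark}

\begin{remark}
Part 2 of Theorem~\ref{thm2} also describes an infinitely deep tank with vertical walls at $x=0$ and $x=\lambda/2$. It does not require the water at either wall to move upward initially. Condition (b) holds, for example, if the velocity has a positive vertical component at all the highest points of $\Gamma(0)$. The interface in (b) may overhang.
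\end{remark}

\begin{remark}
The theorem of \cite{wuq} allows large slopes and velocities, but it requires the scaling invariant $L^2$ norm of the derivative of the velocity to be small. Corollary~\ref{cor} shows that smallness of the slope, height and velocity cannot replace such a condition, even for solutions that are allowed to overturn.
\end{remark}

\begin{remark}
The union over $W>0$ of the discs $|\vv-W\kk|<W/2$ is the open cone of half angle $30^\circ$ about the vertical. This is exactly the set where the action \eqref{projectile} is negative. We make no claim about jets launched outside this cone, or about general non-symmetric impulses on a flat surface. Step 3 of the proof of Theorem~\ref{depth} is two dimensional in an essential way.
\end{remark}

\section{The proofs of Theorems~\ref{thm1} and~\ref{thm2}}\label{proof}

\subsection{The main component, and its direct consequences}

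\begin{proposition}\label{slope}
Let $0\le\theta<\frac12$ and $(1-4\theta^2)W>C_*\ell_{4W}$. For every classical solution on $[0,4W]$,
\begin{equation}\label{eq:slope}
\frac{g_W(t)-g_W(0)}t\ge\frac{g_W(W)-g_W(0)}W>\frac12\theta^2W^2,\qquad0<t\le W .
\end{equation}
\end{proposition}

\begin{proof}
The first inequality is the concavity of Lemma~\ref{concave}. By Theorem~\ref{potential} and \eqref{g0},
\[
g_W(W)-g_W(0)\ge\tfrac18W^3-(C_0+1)\ell W^2>\tfrac12\theta^2W^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that a solution exists. The particle $\alpha_0$ realizes $g_W(0)$. By \eqref{dG} and \eqref{criterion},
\[
g_W(t)\le G_W(z(\alpha_0,t),t)\le g_W(0)+\tfrac12\theta^2W^2t+o(t)\qquad\text{as }t\to0 .
\]
This contradicts \eqref{eq:slope}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For small $\nu>0$ and $0<b<1$, define $Z$ on $\overline{\mathscr P_-}$ by
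\[
Z'(\zeta)=\left(\frac{(\zeta-i)^2}{(\zeta-ib)(\zeta-i(2-b))}\right)^{\nu},\qquad Z(\zeta)-\zeta\to0\ \text{ as }\zeta\to\infty .
\]
This is possible because $Z'=1+O(|\zeta|^{-2})$. Each linear factor has argument in $(-\pi,0)$, so $|\arg Z'|\le2\pi\nu$. Thus $Z$ maps $\mathscr P_-$ conformally onto the region below a smooth graph $z(\alpha)=Z(\alpha)$. Its slope is at most $\tan2\pi\nu<\delta$, and $y=O(|\alpha|^{-1})$. Choose $b$ so that $Z'(0)=(b(2-b))^{-\nu}=4$.

Let $w\in C_c^\infty(\R)$ be nonnegative, with a unique maximum at $\alpha=0$. Take $\psi(\cdot,0)=W(y-\epsilon w)$. The bounded harmonic extension of $y$ is $y-\Im Z^{-1}$. Hence
\[
\vv-W\kk=-W\nabla\Im Z^{-1}-\epsilon W\nabla w^{\mathcal H}.
\]
At $\alpha=0$ this has length at most $(\frac14+C\epsilon)W$, which is less than $\frac13W$ for small $\epsilon$. The function $\psi-Wy=-\epsilon Ww$ is negative at its unique minimum $\alpha=0$, and tends to zero at infinity. Also $\ell_{4W}=O(W^{1/3})$ as $W\to\infty$. So \eqref{criterion} holds with $\theta=\frac13$ and strict inequalities, for large $W$.

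After a small perturbation of the data, the minimum is still attained near $\alpha=0$, and \eqref{criterion} still holds. Finally, rescale as in \S\ref{scaling} with small $\sigma$. This keeps the slope, and makes the height, the velocity and the time $4W$ smaller than $\delta$.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{thm2}]
Apply Proposition~\ref{wall} with $T=4V$ and $s=0$. It gives $V\le144M\ell_{4V}$, which contradicts the assumption because $C_*>144M$. For the flat surface on the line, $V=\kappa|\partial_x|f(0)$ and $\ell_{4V}=O(\kappa^{1/3})$.
\end{proof}

\subsection{The proof of part 2 of Theorem~\ref{thm2}}
We will show that some particle is launched almost vertically. Proposition~\ref{wall} keeps the walls dry above a fixed height, and this removes the horizontal motion of the water that flies high.

By scaling, we may take $\lambda=2$. After a vertical translation, which adds a multiple of $t$ to $\phi$, we may assume that $\max y(\cdot,0)=0$. Suppose that there is a symmetric classical solution on $[0,T]$, with $T=4V_2\kappa$. The constant $V_2$ will be fixed in {\sf Step 2}, in a way that does not depend on $T$.

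In {\sf Steps 1--4} we use the fast time $r=\kappa t$, and the rescaled quantities
\[
\tilde\vv=(\tilde u,\tilde v)=\vv/\kappa,\qquad\tilde P=P/\kappa^2 .
\]
These solve the same equations with gravity $\kappa^{-2}$. All integrals are over the cell $\Omega\cap\{0<x<1\}$, which the flow preserves. The constants $C$, $c$, $c_j$, $s_0$, $V_1$, $V_2$ depend only on $\Gamma(0)$ and $f$. We will choose a small $\epsilon$, then a large $S$, and finally a large $\kappa$. We only consider $0\le r\le S$.

Conservation of energy, together with $\frac d{dr}\iint y_+^2=2\iint y_+\tilde v$, gives
\begin{equation}\label{apriori}
\iint|\tilde\vv|^2\le C,\qquad\iint y_+^2\le Cr^2 .
\end{equation}

{\sf Step 1. A definite amount of water rises.} We claim that there are $s_0,c_1>0$ such that, for all large $\kappa$,
\begin{equation}\label{start}
\iint_{\{y>0\}}(1+y)\ge c_1\qquad\text{at }r=s_0 .
\end{equation}

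In case (b), smoothing $(y-h)_+$ gives a convex function $\chi(y)$ with $0\le\chi'\le1$, vanishing for $y\le h-1$, such that $N(r)=\iint\chi$ has $N'(0)>0$. This derivative does not depend on $\kappa$. By \eqref{second} and \eqref{apriori}, $N''\ge-C\kappa^{-2}(1+r^2)$. So $N(r)\ge N'(0)r-1$ on any fixed interval, once $\kappa$ is large. Since $N\le C+C\iint_{\{y>0\}}(1+y)$, we obtain \eqref{start} for a large $s_0$.

In case (a), choose $k\in\{\pi,2\pi,\dots\}$ and a sign such that $a_0=\pm k\int_0^1f\cos kx\,dx>0$. Let
\[
\chi=\pm\,\omega(y)\,e^{ky}\cos kx+B\,F_0(y).
\]
Here $\omega$ is smooth, with $\omega=1$ for $y\le1$ and $\omega=0$ for $y\ge2$. The function $F_0$ is smooth and convex, with $F_0=0$ for $y\le0$, $F_0''=1$ on $[1,2]$, and $F_0''=0$ for $y\ge3$. For a large constant $B$ we have $\Delta\chi\ge0$, and $\nabla\chi$, $\nabla^2\chi$ are bounded.

The function $N=\iint\chi$ satisfies $N(0)=0$ and $N'(0)=a_0$. By \eqref{second} and \eqref{apriori}, $N''\ge-C$ on $[0,1]$. Hence $N(s_0)\ge a_0s_0/2$ for a small $s_0$. The air below $y=0$ has the same area as the water above it, and $|\chi|\le1$ for $y\le0$. Therefore $N\le C\iint_{\{y>0\}}(1+y)$, and \eqref{start} follows.

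{\sf Step 2. Its vertical motion is asymptotically uniform.} Choose $c>0$ so small that the layer $0<y<2cs_0$ contributes at most $c_1/2$ to \eqref{start}. Fix $F\in C^2(\R)$ with
\[
F=0\ \text{ on }(-\infty,c],\qquad F''>0\ \text{ on }(c,\infty),\qquad F'\le1 .
\]
Put $\xi=y/r$ and $H(r)=\iint rF(\xi)$. Then $H(0+)=0$ and $H(s_0)\ge c_2>0$. By \eqref{apriori}, the water in $\{\xi>c\}$ has area at most $C$, and $\iint\xi_+^2\le C$. Hence
\[
|H'|=\Big|\iint\big(F'(\xi)(\tilde v-\xi)+F(\xi)\big)\Big|\le C .
\]
Identity \eqref{second} gives
\begin{equation}\label{Hconvex}
H''=\frac1r\iint F''(\xi)\big((\tilde v-\xi)^2+\tilde P\big)-\kappa^{-2}\iint F'(\xi).
\end{equation}

We draw two conclusions, for $\kappa$ large in terms of $S$. First, $H''\ge-C\kappa^{-2}$. So $H(r)\ge c_2r/(2s_0)$ on $[s_0,S]$, that is, $\iint F(\xi)\ge c_2/(2s_0)$. The set $\{\xi<V_1\}$ contributes at most $CF(V_1)$ to this integral, and the set $\{\xi>V_2\}$ contributes at most $C/V_2$. Thus there are constants $c<V_1<V_2$ and $c_3>0$ such that
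\begin{equation}\label{mass}
\text{the water in }\{V_1\le\xi\le V_2\}\text{ has area at least }c_3,\qquad s_0\le r\le S .
\end{equation}

Second, integration of \eqref{Hconvex} gives
\[
\int_{s_0}^S\iint F''(\xi)(\tilde v-\xi)^2\,\frac{dr}r\le C .
\]
Let $\epsilon$ be small, with $\epsilon^{-2}\ge s_0$. Take $S=\epsilon^{-n}$, with an integer $n\ge3+C/\epsilon$. By the pigeonhole principle, there is $s\in\{\epsilon^{-3},\dots,\epsilon^{-n}\}$ such that
\begin{equation}\label{vertical}
\int_{\epsilon s}^s\iint F''(\xi)(\tilde v-\xi)^2\,\frac{dr}r\le\epsilon .
\end{equation}

{\sf Step 3. Its horizontal motion is negligible.} We have $E\le C\kappa^2$ and $T=4V_2\kappa$. So $\cE_T\le C\kappa^4$ and $\ell_T\le C\kappa^{2/3}$. By Proposition~\ref{wall}, the particles of the interface on $x=0$ and $x=1$ have upward speed at most $C\kappa^{8/9}$ for $t\le T/2$. For $r\le S$ their heights are therefore at most $CS\kappa^{-1/9}$, which is less than $1$ for large $\kappa$.

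Let $\omega_1\ge0$ be smooth, with $\omega_1=0$ on $(-\infty,1]$ and $\omega_1=1$ on $[2,\infty)$. Consider the field
\[
m=\big(\omega_1(y/\sqrt s)\,(x-\tfrac12),\,0\big)
\]
in the cell, extended by zero. It is $C^1$ on the fluid region, because both walls are dry on its support. By \eqref{mom},
\[
\frac d{dr}\iint m\cdot\tilde\vv=\iint\omega_1(\tilde u^2+\tilde P)+\frac1{\sqrt s}\iint\omega_1'\,(x-\tfrac12)\,\tilde u\,\tilde v .
\]
For $r\le s$, the water above the height $\sqrt s$ has area at most $Cs$, by \eqref{apriori}. So $|\iint m\cdot\tilde\vv|\le C\sqrt s$, and
\begin{equation}\label{horizontal}
\frac1s\int_0^s\iint_{\{y>2\sqrt s\}}\tilde u^2\,dr\le\frac C{\sqrt s}\le C\epsilon .
\end{equation}

{\sf Step 4. Choice of a particle.} To each particle of the cell assign the number
\[
e=\int_{\epsilon s}^sF''(\xi)(\tilde v-\xi)^2\,\frac{dr}r+\frac1s\int_0^s\mathbf 1_{\{y>2\sqrt s\}}\,\tilde u^2\,dr+\frac1s\int_0^{\epsilon s}|\tilde\vv|^2\,dr,
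\]
computed along its trajectory. The flow preserves area. So \eqref{vertical}, \eqref{horizontal} and \eqref{apriori} show that the integral of $e$ over all particles is at most $C\epsilon$. By \eqref{mass}, there is a particle with
\[
V:=\xi(s)\in[V_1,V_2],\qquad e\le C\epsilon .
\]

Along this particle, $r\,d\xi/dr=\tilde v-\xi$. On the interval $I=[\frac12(c+V_1),V_2+1]$, the function $F''$ has a positive lower bound. Going backward from $r=s$, and as long as $\xi\in I$, the Cauchy--Schwarz inequality gives
\[
|\xi(r)-V|\le C\sqrt{\epsilon\log(1/\epsilon)},\qquad r\ge\epsilon s .
\]
For small $\epsilon$, it follows that $\xi$ stays in $I$ on all of $[\epsilon s,s]$. Hence
\[
\frac1s\int_{\epsilon s}^s(\tilde v-V)^2\,dr\le C\epsilon\log(1/\epsilon).
\]
On the same interval, $y\ge c\,\epsilon s>2\sqrt s$, because $s\ge\epsilon^{-3}$. So the second term of $e$ controls $\tilde u$ there. The third term controls the motion on $[0,\epsilon s]$. We now fix $\epsilon$ so small that
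\begin{equation}\label{particle}
\frac1s\int_0^s|\tilde\vv|^2\,dr\le\frac98V^2,\qquad\max f-\min f\le\frac{V^2s}{100}.
\end{equation}

{\sf Step 5. Conclusion.} Return to the original variables, and put $t_1=s/\kappa$ and $W=\kappa V$. Then $4W\le T$, and $t_1/W\to0$ as $\kappa\to\infty$. At time $t_1$ our particle has height $y=Wt_1$. By \eqref{particle}, $\int_0^{t_1}|\vv|^2dt\le\frac98W^2t_1$ along it. So \eqref{dG}, applied to $G_0$, gives
\[
G_0\le\kappa\max f+\big(\tfrac9{16}+\tfrac1{200}\big)W^2t_1
\]
at this particle at time $t_1$, for large $\kappa$. Now
\[
G_W=G_0-Wy+\tfrac12W^2t-\tfrac12Wt^2-\tfrac16W^3 .
\]
Also $g_W(0)\ge\kappa\min f-\frac16W^3$, because $y\le0$ on $\Gamma(0)$. Using \eqref{inside}, the second inequality in \eqref{particle}, and $W^2t_1=\kappa V^2s$, we obtain
\[
g_W(t_1)-g_W(0)\le\big(\tfrac1{16}+\tfrac1{200}+\tfrac1{100}\big)W^2t_1<\tfrac12\big(\tfrac25\big)^2W^2t_1 .
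\]
Finally, $\ell_{4W}\le C\kappa^{2/3}$ while $W\ge V_1\kappa$. For large $\kappa$, Proposition~\ref{slope} therefore applies with $\theta=\frac25$, and it gives the opposite inequality. This contradiction proves part 2 of Theorem~\ref{thm2}, with $K=4V_2$ in our normalization. \qed

\appendix

\section{Notations}\label{notations}
The interface is $z(\alpha,t)=x+iy$, in the Lagrangian parameter $\alpha$, and $\psi(\alpha,t)$ is the potential on it. The velocity is $\vv=(u,v)$, the upward unit vector is $\kk$, and the outward unit normal is $\nn$. We write $y_+=\max\{y,0\}$, and $\triangle$ for the symmetric difference of sets. The quantities $\cE_T$ and $\ell_T$ are defined at the beginning of \S\ref{main1}. The functions $G_W$ and $g_W$ are defined in \eqref{GW} and \eqref{gW}. The universal constants $M$, $C_0$ and $C_*$ are fixed in Theorem~\ref{depth}, Theorem~\ref{potential} and \S\ref{main2}.

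\section{Identities and two elementary lemmas}\label{iden}

Consider a classical solution with gravity $\mathsf g$, so that $D_t\vv=-\nabla P-\mathsf g\kk$. Let $m$ be a $C^1$ vector field on the closed fluid region, with bounded support there. The transport theorem, an integration by parts, and the condition $P=0$ on $\Gamma(t)$ give
\begin{equation}\label{mom}
\frac d{dt}\iint_{\Omega(t)}m\cdot\vv=\iint_{\Omega(t)}\big(D_tm\cdot\vv+P\dv m-\mathsf g\,m\cdot\kk\big).
\end{equation}
Only the values of $m$ in the fluid are used. For a $C^2$ function $\chi$, apply \eqref{mom} with $m=\nabla\chi$ to get
\begin{equation}\label{second}
\frac{d^2}{dt^2}\iint_{\Omega(t)}\chi=\iint_{\Omega(t)}\big(\chi_{tt}+2\vv\cdot\nabla\chi_t+\vv\cdot(\nabla^2\chi)\vv+P\Delta\chi-\mathsf g\,\chi_y\big).
\end{equation}
In the periodic case, \eqref{second} also holds over one period for periodic $\chi$ that decay exponentially, with their derivatives, as $y\to-\infty$. If $\chi$ is even and the solution is symmetric, it holds over half a period.

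\begin{lemma}\label{minp}
Let $U$ be an open set contained in a half plane $\{y<H\}$. Let $q$ be continuous on $\overline U$, superharmonic in $U$, and bounded below. Then $\inf_Uq=\inf_{\partial U}q$.
\end{lemma}

\begin{proof}
The function $q+\epsilon\log|z-i(H+1)|$ is superharmonic, is at least $q$, and tends to $+\infty$ at infinity. Apply the minimum principle and let $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{touch}
Let $g$ be continuous on a compact interval. Suppose that for each interior point $t_0$ there is a $C^2$ function $q\ge g$, defined near $t_0$, with $q(t_0)=g(t_0)$ and $q''(t_0)\le0$. Then $g$ is concave.
\end{lemma}

\begin{proof}
Otherwise there are a subinterval $[a,b]$ and an affine function $L$ such that $g-L$ vanishes at $a$ and $b$ and is negative somewhere between them. For small $\epsilon>0$, the function $g-L+\epsilon(t-a)(b-t)$ then has an interior minimum $t_0$. The same function with $q$ in place of $g$ has a local minimum at $t_0$. So $q''(t_0)\ge2\epsilon$, a contradiction.
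\end{proof}

\end{document}
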